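\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gl}{\lambda}
\newcommand{\IP}[2]{\langle#1\,,#2\rangle}
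\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\parskip=4pt

\title[Associated varieties and the spectrum of restrictions]{Associated varieties and the spectrum of restricted unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the restriction of an irreducible unitary representation of a real reductive group to a reductive algebraic subgroup is a countable sum of direct integrals, with respect to Lebesgue measure, of unitarily induced representations. The restriction is discrete if and only if the restriction of the Harish-Chandra module is. For a symmetric subgroup, discreteness forces finite multiplicities and is decided by the associated variety. These statements about discreteness were conjectured by Kobayashi for symmetric subgroups.
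\end{abstract}

\maketitle

\section*{Introduction}

Let $G_\R$ be a real reductive group with maximal compact subgroup $K_\R$. Let $\pi$ be an irreducible unitary representation of $G_\R$, with Harish-Chandra module $X$. The associated variety $AV(X)$ and the associated cycle are algebraic invariants, determined by the $K_\R$-types of $X$. They nevertheless control analytic properties of $\pi$. They give the leading singularity of the character \cite{SV} and, in the setting of \cite{MPVZ}, the dimension of the Dirac index. One would like them to control also the spectrum of $\pi$ on a reductive subgroup $G'_\R$, and with it the spectrum of the Dirac operator of that subgroup.

Kobayashi proved that if $X$ is a direct sum of irreducible $(\fg',K')$-modules, then every element of $AV(X)$ has nilpotent restriction to $\fg'$ \cite{Ko98}. This does not decide whether the Hilbert space of $\pi$ decomposes discretely, because an irreducible subrepresentation of the Hilbert space need not contain a nonzero $K_\R$-finite vector. For symmetric subgroups, Kobayashi conjectured that the two notions of discreteness agree and that they imply finite multiplicities \cite{Ko00}. We prove both conjectures. They are deduced from a description of the whole spectrum, valid for all $\pi$ and $G'_\R$.

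\smallskip
\noindent{\bf Theorem A.} \emph{There is a unitary equivalence
$$
\pi|_{G'_\R}\simeq\widehat{\bigoplus_{j\in J}}\; m_j\int^\oplus_{C_j}\Ind_{P_j}^{G'_\R}(\sigma_j\otimes e^{iy})\,dy ,
$$
with $J$ countable and $m_j\in\{1,2,\dots,\infty\}$. Here $P_j$ is a parabolic subgroup of $G'_\R$ and $\sigma_j$ is an irreducible unitary representation of its Levi factor. The set $C_j$ is an open cone in a subspace $\fb_j\subset\fa_j^*$, where $\fa_j$ is the split part of the center of the Levi subalgebra, and $dy$ is Lebesgue measure on $\fb_j$. The induced representation is irreducible for almost all $y$, and a given $K'_\R$-type occurs in it for only finitely many $j$.}
\smallskip

The terms with $\fb_j=0$ make up the discrete spectrum. The theorem excludes singular continuous spectrum, continuous families of complementary series, and infinitely many inequivalent discrete components sharing a $K'_\R$-type. It does not identify the $\sigma_j$ or the $m_j$. The associated variety gives a lower bound for the spaces $\fb_j$.

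\smallskip
\noindent{\bf Theorem B.} \emph{\textup{(1)} The restriction $\pi|_{G'_\R}$ is a Hilbert direct sum of irreducible representations if and only if $X$ is a direct sum of irreducible $(\fg',K')$-modules.}

\noindent\emph{\textup{(2)} The image of $AV(X)$ in $\fg'^*/\!/G'$ is contained in the union of the images of the spaces $\fb_j\otimes\C$. In particular, $\pi|_{G'_\R}$ has continuous spectrum if some element of $AV(X)$ has non-nilpotent restriction to $\fg'$.}
\smallskip

We do not prove the reverse inclusion in (2). For symmetric subgroups, however, the associated variety decides discreteness completely.

\smallskip
\noindent{\bf Theorem C.} \emph{Suppose that $\fg'$ is the fixed point algebra of an involution of $\fg_\R$ commuting with the Cartan involution. The following are equivalent.
\begin{enumerate}
\item $\pi|_{G'_\R}$ is a Hilbert direct sum of irreducible representations.
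\item Every $K'_\R$-type has finite multiplicity in $\pi$.
\item Every $K'$-invariant regular function on $AV(X)$ is constant.
\end{enumerate}
When they hold, all multiplicities in $\pi|_{G'_\R}$ are finite.}
\smallskip

The proof of Theorem A uses very little about $\pi$, and it also applies to homogeneous spaces. No sphericity is assumed in the next statement.

\smallskip
\noindent{\bf Theorem D.} \emph{Let $G'_\R$ be the full preimage in $G_\R$ of $G'(\R)$. Then the representation of $G_\R$ on $L^2(G_\R/G'_\R)$ has a decomposition of the form in Theorem A, with $G_\R$ in place of $G'_\R$.}
\smallskip

There are three steps in the proof of Theorem A. First, the nilpotent $K$-orbits that carry associated cycles are finite in number and have half the dimension of their $G$-orbits, so the matrix coefficients of $X$ are holonomic. Averaging them over conjugacy classes of a compact form of $G'$, we find that the Laplace transform of the spectral measure of a vector in $X$ is a holonomic function on a torus (Prop.~\ref{prop:hol}). Second, this allows us to express the spectral measure by contour integrals of meromorphic functions with poles on hyperplanes (Prop.~\ref{prop:order}). Third, we move the contours, and unitarity shows that the residues which remain are absolutely continuous measures on affine subspaces (Thm.~\ref{thm:measure}). No Plancherel formula for $G'_\R$ is used.

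The last step is modelled on the residue calculus of Langlands \cite{La}, in the form given by Heckman and Opdam \cite{HO}. The second follows the work of Sabbah \cite{Sa} and Loeser and Sabbah \cite{LS} on holonomic modules and Mellin transforms. Kobayashi's conjectures have been studied for discrete series in \cite{ZL,DGV}. The closest general result known to us is due to Kitagawa \cite{Ki}, who shows that the algebraic support of the center of $\cU(\fg')$ on $X$ is a union of affine subspaces and applies this to continuous spectrum. For real spherical spaces, results much more precise than Theorem D are known; see \cite{DKKS} and its references.

Theorems A and D are proved in Section \ref{sec:proof}, and Theorems B and C in Section \ref{sec:discrete}. Section \ref{sec:appl} treats the Dirac operator of $G'_\R$ and tensor products. A lemma on holonomic modules is proved in the appendix.

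\noindent{\bf Notation.} $G$ is a connected complex reductive group defined over $\R$, and $G_\R$ is a finite central cover of an open subgroup of $G(\R)$. We fix a Cartan involution $\theta$, write $K$ for the complexification of $K_\R$, and write $\fg=\fk+\fp$. The form $B$ on $\fg_\R$ is invariant under $G_\R$ and $\theta$, negative on $\fk_\R$ and positive on $\fp_\R$. It identifies $\fg^*$ with $\fg$. The cone of nilpotent elements of $\fp$ is $\cN_\theta$, and $\cZ(\fg)$ is the center of $\cU(\fg)$.

The subgroup $G'\subset G$ is connected, reductive, algebraic, $\theta$-stable and defined over $\R$, and $G'_\R$ is an open subgroup of the preimage of $G'(\R)$. Objects attached to it carry a prime. The orthogonal projection $\fg\to\fg'$ is $\pr$.

For a smooth affine variety $Z$, the ring of algebraic differential operators is $D(Z)$. We use the following facts from \cite[Ch.~3]{HTT} and \cite[Ch.~15]{MR}. A finitely generated $D(Z)$-module is holonomic if and only if its Gelfand-Kirillov dimension is at most $\dim Z$. Holonomic modules have finite length and finite dimensional endomorphism algebras. Holonomicity passes to subquotients, and to the cohomology of inverse and direct images.

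\section{Associated varieties and holonomic representations}

Suppose that $X$ is a Harish-Chandra module and $X_0$ is a finite dimensional $K$-stable generating subspace. The associated variety $AV(X)\subset\cN_\theta$ is the support of the $S(\fg)$-module $\gr X$ attached to the filtration $\cU_n(\fg)X_0$; see \cite{Vo}. The group $K$ has finitely many orbits on $\cN_\theta$, and each has half the dimension of the $G$-orbit containing it \cite{KR}.

The germs of holomorphic functions at $1\in G$ form a $D(G)$-module. A real analytic function near $1\in G_\R$ defines such a germ.

\begin{Def}
A unitary representation $(\pi,\cH)$ of $G_\R$ is \emph{holonomic} if $\cH$ has a dense $(\fg,K)$-submodule $X$ of countable dimension, consisting of smooth $K_\R$-finite vectors, with the following property. The functions $c_{v,w}(g)=\IP{\pi(g)v}{w}$, for $v,w\in X$, are real analytic near $1$, and their germs all lie in one holonomic $D(G)$-module of germs.
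\end{Def}

We will integrate holonomic functions by means of one special case of the direct image. Let $Y$ and $Z$ be smooth affine varieties. Suppose that the vector fields $x_1,\dots,x_n$ span every tangent space of $Y$ and preserve a volume form. If $N$ is holonomic on $Y\times Z$, then
\begin{equation}\label{eqn:push}
N\Big/\sum_l x_lN\quad\text{is a holonomic $D(Z)$-module,}
\end{equation}
since it is the top de Rham cohomology of $N$ along $Y$.

\begin{Prop}\label{prop:examples}
\textup{(1)} Irreducible unitary representations are holonomic, with $X$ the Harish-Chandra module.

\textup{(2)} The restriction to $G'_\R$ of a holonomic representation is holonomic, with the same $X$.

\textup{(3)} The representation in Theorem D is holonomic.
\end{Prop}

\begin{proof}
(1) This is well known; compare \cite{Gi}. The vectors of $X$ are analytic. All the $c_{v,w}$ lie in the module $N$ generated by those with $v,w\in X_0$. The generators are killed by $\fk$ and by $\cZ(\fg)$ modulo operators of lower order, on the left and on the right. The characteristic variety of $N$ is therefore contained in
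$$
\{(g,\xi)\in G\times\fg:\ \xi\in\cN_\theta,\ \Ad(g)\xi\in\cN_\theta\}.
$$
This set is a finite union of pieces indexed by pairs $\cO_1,\cO_2$ of $K$-orbits in a common $G$-orbit $G\cdot\xi$. Such a piece has dimension $\dim\cO_1+\dim\cO_2+\dim G^\xi=\dim G$.

(2) The restrictions to $G'$ of the germs in a holonomic module $N$ span a quotient of the inverse image of $N$.

(3) Embed the affine variety $Y=G/G'$ as a closed orbit in a representation defined over $\R$. Choose a $K_\R$-invariant positive quadratic form $Q$ on the real points of that representation. The space $G_\R/G'_\R$ is a union of components of $Y(\R)$. Its invariant measure comes from an invariant volume form on $Y$, and has polynomial growth. The functions $Pe^{-Q}$, with $P$ a polynomial, form a dense $(\fg,K)$-submodule $X$.

The module
$$
N=\C[Y\times G]\,e^{-Q(g^{-1}y)-Q(y)}
$$
is an integrable connection, so it is holonomic. For $g$ in a complex neighborhood of $1$, its elements decay rapidly on $Y(\R)$. Integration over $G_\R/G'_\R$ is a $D(G)$-linear map from $N$ to germs, and it kills the derivatives along the vector fields given by $\fg$. Its image contains all the $c_{v,w}$ and is holonomic by (\ref{eqn:push}).
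\end{proof}

Theorems A and D thus follow from a statement about holonomic representations of a single group. \emph{In Sections \ref{sec:measure} to \ref{sec:proof} we call this group $G_\R$, and we fix a holonomic representation $(\pi,\cH,X)$ of it.}

\section{Spectral measures}\label{sec:measure}

Let $T\subset G$ be a $\theta$-stable maximal torus defined over $\R$. It has Lie algebra $\fh$, dimension $r$ and Weyl group $W$. Let $V\subset\fh$ be the real span of the cocharacters. Real and imaginary parts in $\fh^*$ are taken with respect to $V^*$. The form $B$ gives a Euclidean structure on $V^*$, whose complex bilinear extension is written $(\,,\,)$. A \emph{tube} is a set $\{\gl\in\fh^*:|\re\gl|\le R\}$.

Write $z_p\in\cZ(\fg)$ for the element corresponding to $p\in S(\fh)^W$ under the Harish-Chandra isomorphism. If a representation has infinitesimal character $\gl$, its Hermitian dual has infinitesimal character $\theta\bar\gl$. The infinitesimal characters of unitary representations therefore lie in the $W$-stable set
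\begin{equation}\label{eqn:Y}
\mathcal Y=\bigcup_{\tau\in W\theta}\mathcal Y_\tau,\qquad
\mathcal Y_\tau=\{\gl:\ \tau\re\gl=\re\gl,\ \ \tau\im\gl=-\im\gl\}.
\end{equation}

\begin{Lem}\label{lem:tube}
The infinitesimal characters of the irreducible unitary representations containing a given $K_\R$-type lie in a tube.
\end{Lem}

\begin{proof}
By the Langlands classification, such a representation is a subquotient of some $\Ind_{MAN}^{G_\R}(\delta\otimes e^\nu)$, with $\delta$ in the discrete series of $M$ and $\re\nu$ its Langlands exponent. The matrix coefficients are bounded, so $|\re\nu|\le|\rho|$ by \cite[IV.5.2]{BW}. By Frobenius reciprocity, $\delta$ contains one of finitely many $(M\cap K_\R)$-types. By a theorem of Harish-Chandra, only finitely many discrete series do so.
\end{proof}

Decompose $\pi$ into irreducible representations and collect those with the same infinitesimal character. This gives
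$$
\pi=\int^\oplus_{\fh^*/W}\pi_\chi\,d\eta(\chi).
$$
The components $v_\chi$ of a smooth vector $v$ are smooth for almost all $\chi$, and $\cU(\fg)$ acts componentwise. For $v\in X$, let $\mu_v$ be the $W$-invariant measure on $\fh^*$ whose image in $\fh^*/W$ is $\|v_\chi\|^2d\eta$. Then
\begin{equation}\label{eqn:moments}
\int p\,d\mu_v=\IP{z_pv}{v},\qquad \int|p|^2\,d\mu_v=\|z_pv\|^2\qquad(p\in S(\fh)^W).
\end{equation}
By Lemma \ref{lem:tube}, $\mu_v$ is supported in the intersection of $\mathcal Y$ with a tube, say of radius $R$.

Let $\Lambda\subset V^*$ be the lattice generated by $\rho$ and the characters of $T$. Put
$$
D=\bigoplus_{\kappa\in\Lambda}e^\kappa\,\C[\partial],
$$
where $\C[\partial]$ is the ring of constant coefficient operators on $\fh$. This is the ring of differential operators on a finite cover of $T$.

\begin{Prop}\label{prop:hol}
The Laplace transform
$$
M_v(x)=\int e^{\gl(x)}\,d\mu_v(\gl)
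$$
is real analytic on $V$, and all its derivatives are $O(e^{R|x|})$. The $D$-module $\cM$ generated by all the $M_v$, $v\in X$, is holonomic.
\end{Prop}

\begin{proof}
Apply (\ref{eqn:moments}) to $p=(\gl,\gl)^n$. Cauchy's estimates for $c_{v,v}$ give $\int|(\gl,\gl)|^{2n}d\mu_v\le C^{n+1}(4n)!$. On the support of $\mu_v$ we have $|\gl|^2\le2R^2+|(\gl,\gl)|$. Hence $e^{\epsilon|\gl|}$ is integrable for some $\epsilon>0$, and the first assertion follows. It remains to show that the germs of the $M_v$ at $0$ lie in one holonomic module.

Let $N$ be a holonomic $D(G)$-module of germs containing all the $c_{v,v}$. Let $U$ be a maximal compact subgroup of $G$. For $\varphi\in N$, the average
$$
\varphi^\natural(g)=\int_U\varphi(ugu^{-1})\,du
$$
is defined for $g$ near $1$. Let $\Delta=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})\in\C[\Lambda]$, and let $\Pi(\partial)$ be the product of the derivatives along the positive coroots. The constant $c=(\Pi(\partial)\Delta)(0)$ is nonzero. Set
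$$
I\varphi=c^{-1}\,\Pi(\partial)\bigl(\Delta\cdot\varphi^\natural\circ\exp\bigr).
$$
This is a $W$-invariant germ on $\fh$. Since $\Delta$ vanishes at $0$ to order $\deg\Pi$, we have $I\varphi(0)=\varphi(1)$. Harish-Chandra's formula for radial parts \cite{HC} gives $p(\partial)I\varphi=I(z_p\varphi)$ for $p\in S(\fh)^W$. Therefore
$$
(p(\partial)Ic_{v,v})(0)=\IP{z_pv}{v}=(p(\partial)M_v)(0).
$$
These numbers determine a $W$-invariant germ, so $M_v=Ic_{v,v}$.

The functions $(u,t)\mapsto\varphi(utu^{-1})$, for $\varphi\in N$, are defined near $U\times\{1\}$ in $G\times T$. Over $\C[G\times T]$ they span a quotient of an inverse image of $N$, which is holonomic. Integration over $U$ is $D(T)$-linear and kills derivatives along invariant vector fields on $G$. By (\ref{eqn:push}), all the $\varphi^\natural|_T$ lie in one holonomic $D(T)$-module. Pulling back to the cover and applying $\Pi(\partial)\Delta\in D$ completes the proof.
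\end{proof}

\begin{Example}
Restrict a holomorphic discrete series representation of $SL(2,\R)$ to the positive diagonal subgroup. Let $v$ be a unit vector of lowest weight $k$. Then $M_v(x)=(\cosh x)^{-k}$, and
$$
(\partial+k)M_v=-e^{-2x}(\partial-k)M_v .
$$
So $\partial+k$ improves the decay as $x\to+\infty$. The measure $\mu_v$ lives on $i\R$, where it is a multiple of $|\Gamma(\frac{k+iy}2)|^2dy$. The next two sections reproduce these features in general.
\end{Example}

\section{Laplace transforms over cones}\label{sec:cones}

Choose finitely many of the $M_v$ that generate $\cM$, and let $E$ be the span of all their derivatives. Then $\cM=\sum_\kappa e^\kappa E$. There is a single $R_0$ such that every element of $E$ is $O(e^{R_0|x|})$.

We apply Proposition \ref{prop:fan} of the appendix to the tuple of these generators, which lies in a finite sum of copies of $\cM$. It decomposes $V$ into finitely many rational simplicial cones $\Gamma$ with disjoint interiors. For each $\Gamma$, and each generator $\xi$ of an edge of $\Gamma$, it gives a nonzero polynomial $b=b_{\Gamma,\xi}$ with
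\begin{equation}\label{eqn:b}
b(\partial_\xi)E\subset\sum_{\kappa|_\Gamma\le0,\ \kappa(\xi)<0}e^\kappa E .
\end{equation}
We scale the edge generators so that $\Lambda(\xi)\subset\Z$.

Let $\cA$ be the set of $W$-translates of the hyperplanes
$$
\{\gl\in\fh^*:\gl(\xi)=c+n\},\qquad b_{\Gamma,\xi}(c)=0,\quad n\in\Z .
$$
A \emph{flat} is a nonempty intersection of members of $\cA$; we count $\fh^*$ as a flat. A flat can be written uniquely as $F=\gl_F+\fb_F\otimes\C$, where $\fb_F\subset V^*$ is a subspace and $\gl_F\perp\fb_F$. Its \emph{axis} is
$$
F^t=\gl_F+i\fb_F .
$$
The following is clear from the definition of $\cA$.
\begin{equation}\label{eqn:finite}
\text{Finitely many flats meet each tube, and $\im\gl_F$ takes finitely many values.}
\end{equation}

By an \emph{$F$-denominator} we mean a product of affine linear forms, each defining a member of $\cA$ that does not contain $F$. A meromorphic function $m$ on $F$ is \emph{tame} if, for every tube, there is an $F$-denominator $q$ such that $qm$ is holomorphic and polynomially bounded on the part of $F$ in that tube. By Cauchy's estimates, derivatives of tame functions are tame. For the same reason, factors of $q$ that are not needed to make $qm$ holomorphic may be omitted, on a slightly smaller tube.

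\begin{Prop}\label{prop:tame}
Let $M\in\cM$, and let $\Gamma$ be one of the cones, with edge generators $\xi_1,\dots,\xi_r$. The integral
$$
m_\Gamma(\gl)=\int_\Gamma e^{-\gl(x)}M(x)\,dx
$$
converges when all $\re\gl(\xi_l)$ are large, and it extends to a tame function on $\fh^*$.
\end{Prop}

\begin{proof}
Write $x=\sum t_l\xi_l$, $\gl_l=\gl(\xi_l)$, $\partial_l=\partial_{\xi_l}$ and $b_l=b_{\Gamma,\xi_l}$. For $n\in\Z^r$, let $E_n$ be the sum of the spaces $e^\kappa E$ with $\kappa(\xi_l)\le n_l$ for all $l$. It is stable under $\C[\partial]$. Its elements are $O(\exp\sum_l(R_1+n_l)t_l)$ on $\Gamma$, for a fixed $R_1$. By (\ref{eqn:b}),
$$
b_l(\partial_l-n_l)E_n\subset E_{n-e_l},
$$
where $e_l$ is the $l$-th unit vector.

Suppose that $M\in E_{(a,\dots,a)}$. Given a large integer $N$, put $B_l(s)=\prod_{-N<n\le a}b_l(s-n)$. For $S\subset\{1,\dots,r\}$ and any derivative $M'$ of $M$, we obtain
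\begin{equation}\label{eqn:decay}
\prod_{l\in S}B_l(\partial_l)M'=O\Bigl(\exp\sum_{l\in S}(R_1-N)t_l\Bigr)
\end{equation}
on the face of $\Gamma$ where $t_l=0$ for $l\notin S$.

Integration by parts in one variable gives
$$
B(s)\int_0^\infty e^{-st}u\,dt=\int_0^\infty e^{-st}B(\partial)u\,dt+\sum_k q_k(s)u^{(k)}(0),
$$
with polynomials $q_k$. Use this in each variable. It expresses $\prod_lB_l(\gl_l)\cdot m_\Gamma(\gl)$ as a finite combination, with polynomial coefficients, of Laplace transforms of the functions (\ref{eqn:decay}) over their faces. These transforms are holomorphic and bounded where all $\re\gl_l\ge R_1-N+1$. Since $N$ is arbitrary, $m_\Gamma$ is tame.
\end{proof}

\section{Residues}\label{sec:res}

Let $\cT$ be the algebra of entire functions on $\fh^*$ that decrease rapidly on every tube. It contains $e^{(\gl,\gl)}$, and it is stable under differentiation and under multiplication by polynomials.

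A \emph{contour} in a flat $F$ is a set $\zeta+i\fb_F$ with $\zeta\in F$. We give it Lebesgue measure $dy$. It is \emph{generic} if it meets only those members of $\cA$ that contain $F$. A functional on $\cT$ has \emph{order at most $k$} if it is a finite sum of functionals
\begin{equation}\label{eqn:elem}
f\mapsto\int_{\zeta+i\fb_F}(Pf)\,m\,dy,\qquad\dim F\le k .
\end{equation}
Here the contour is generic, $m$ is tame on $F$, and $P$ is a constant coefficient differential operator on $\fh^*$.

\begin{Prop}\label{prop:order}
For $v\in X$, the functional $f\mapsto\int f\,d\mu_v$ has order at most $r$.
\end{Prop}

\begin{proof}
With compatible normalizations of the measures, $f(\gl)=\int_V\check f(x)e^{\gl(x)}dx$, where
$$
\check f(x)=\int_{\zeta+iV^*}f(\gl)e^{-\gl(x)}\,dy .
$$
This function is independent of $\zeta$, so it decays faster than any exponential. For each $\Gamma$ choose a generic $\zeta_\Gamma$ in the domain of convergence of Proposition \ref{prop:tame} for $M=M_v$. Fubini's theorem gives
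$$
\int f\,d\mu_v=\sum_\Gamma\int_\Gamma\check f\,M_v\,dx=\sum_\Gamma\int_{\zeta_\Gamma+iV^*}f\,m_\Gamma\,dy .\qedhere
$$
\end{proof}

\begin{Lem}\label{lem:shift}
Replacing the contour in \textup{(\ref{eqn:elem})} by another generic contour in $F$ changes the functional by one of order at most $\dim F-1$. The same is true for the contour $F^t$, provided that $m$ has no poles on it.
\end{Lem}

\begin{proof}
The real parts of the nongeneric contours form a locally finite set of walls in $\re\gl_F+\fb_F$. It suffices to cross one wall, at a point lying on no other. Take a coordinate $s$ on $F$, with real linear part, such that the wall is given by $\re s=0$. The poles over the wall lie on finitely many flats $F'=\{s=c\}$.

By the residue theorem in $s$, the change is a sum of integrals over contours in these flats. The integrands are products of derivatives of $f$ with Laurent coefficients of $m$ along $F'$. These coefficients are tame on $F'$. The new contours are generic by the choice of the crossing point.

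If $m$ has no poles on $F^t$, then it is holomorphic and polynomially bounded on all nearby contours, uniformly. So $F^t$ may be moved to a generic contour without changing the integral.
\end{proof}

Unitarity enters through the next lemma and through the shape of the sets $\mathcal Y_\tau$.

\begin{Lem}\label{lem:unique}
Let $Y$ be the intersection of $\mathcal Y$ with a tube. A finite complex measure on $Y$ that annihilates $\cT$ is zero.
\end{Lem}

\begin{proof}
The algebra $\cT^W$ is stable under $f\mapsto f^*$, where $f^*(\gl)=\overline{f(\theta\bar\gl)}$. On $Y$ we have $f^*=\bar f$. This algebra separates $W$-orbits and has no common zero. By the Stone-Weierstrass theorem, it is dense in $C_0(Y/W)$. So the closure of $\cT$ in $C_0(Y)$ is a $C_0(Y/W)$-module. Every function on a $W$-orbit is the restriction of an element of $\cT$. A partition of unity on $Y/W$ now shows that $\cT$ is dense in $C_0(Y)$.
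\end{proof}

\begin{Thm}\label{thm:measure}
Let $\mu$ be a positive measure with finite moments of all orders, supported in $\mathcal Y\cap\{|\re\gl|\le R\}$. Suppose that $f\mapsto\int f\,d\mu$ has order at most $k$. Then
$$
\mu=\sum_F m_F\,dy|_{F^t},
$$
a finite sum over flats of dimension at most $k$. Each $m_F$ is tame on $F$, and is real analytic and nonnegative on $F^t$.
\end{Thm}

\begin{proof}
We use induction on $k$. A polynomial $q$ that vanishes to high order on all the flats occurring in the functional satisfies $\int qf\,d\mu=0$ for all $f\in\cT$. So $q\mu=0$, by Lemma \ref{lem:unique}. Hence $\mu$ is supported on the union of these flats. This settles the case $k=0$.

Let $k\ge1$. On each $k$-dimensional flat that occurs, use Lemma \ref{lem:shift} to bring all the terms to one contour. Then integrate the tangential derivatives by parts. We get
\begin{equation}\label{eqn:top}
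\int f\,d\mu=\sum_{\dim F=k}\ \sum_\alpha\int_{\zeta_F+i\fb_F}(\partial_n^\alpha f)\,m_{F,\alpha}\,dy+\ell(f).
\end{equation}
Here $n=(n_1,\dots,n_{r-k})$ are affine coordinates normal to $F$ and vanishing on it, and $\ell$ has order at most $k-1$.

Fix one such $F$. No other flat occurring in (\ref{eqn:top}), including those in $\ell$, contains $F$. So there is an $F$-denominator $q=q_F$ that vanishes to high order on all of them. We also require that the $qm_{F,\alpha}$ be holomorphic and polynomially bounded on a tube containing $\zeta_F$ and $\gl_F$ in its interior. The measure $q\mu$ is supported on $F$. For $f$ divisible by $q$, only the terms attached to $F$ survive in (\ref{eqn:top}).

\emph{There are no normal derivatives.} Suppose that $\alpha\ne0$ has maximal length among the indices with $m_{F,\alpha}\ne0$. Take $f=q\,n^\alpha g$ with $g\in\cT$. The left side of (\ref{eqn:top}) is zero, and the right side is $\alpha!\int g\,q\,m_{F,\alpha}\,dy$. As $g$ is arbitrary, $m_{F,\alpha}=0$, a contradiction. Writing $m_F=m_{F,0}$ and moving the contour, we find that
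\begin{equation}\label{eqn:q}
\int g\,q\,d\mu=\int_{F^t}g\,q\,m_F\,dy\qquad(g\in\cT).
\end{equation}

\emph{If $F^t\not\subset\mathcal Y$, then $m_F=0$.} Suppose that $F$ meets $\mathcal Y_\tau$ in a point $\gl$. If $\tau=-1$ on $\fb_F$, then $\re\gl\perp\fb_F$, because $\tau$ is an isometry fixing $\re\gl$. In that case $F^t=\gl+i\fb_F\subset\mathcal Y_\tau$, contrary to assumption. So $\fb_F\cap\ker(\tau+1)$ is a proper subspace of $\fb_F$.

It follows that, on the support of $q\mu$, the vector $\im(\gl-\gl_F)$ lies in a finite union of proper affine subspaces of $\fb_F$. Let $y_0\in\fb_F$ be at distance greater than $R$ from this union. In (\ref{eqn:q}) take
$$
g_s(\gl)=s^{k/2}\exp\bigl(s\,(\gl-\gl_F-iy_0,\gl-\gl_F-iy_0)\bigr),\qquad s\to\infty .
$$
At $\gl=\gl_F+a+iy\in F$ we have $|g_s|=s^{k/2}e^{s(|a|^2-|y-y_0|^2)}$, and $|a|\le|\re\gl|$. So the left side of (\ref{eqn:q}) tends to $0$. The right side tends to a nonzero constant times $(qm_F)(\gl_F+iy_0)$. Thus $m_F$ vanishes on an open subset of $F^t$, and hence identically.

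In all cases, therefore, the two sides of (\ref{eqn:q}) are given by measures on $\mathcal Y$. Multiply them by $e^{(\gl,\gl)}$ to make them finite. Lemma \ref{lem:unique} shows that they are equal. So the restriction of $\mu$ to $F\smallsetminus\{q_F=0\}$ is $m_F\,dy|_{F^t}$.

In particular, $m_F$ is nonnegative and integrable on $F^t$. A polar hyperplane of $m_F$ that met $F^t$ would meet it in real codimension one, and this would contradict integrability. So $m_F$ has no poles on $F^t$.

The sets $F\smallsetminus\{q_F=0\}$ are disjoint. Hence
$$
\mu'=\mu-\sum_{\dim F=k}m_F\,dy|_{F^t}
$$
satisfies $0\le\mu'\le\mu$. By (\ref{eqn:top}) and Lemma \ref{lem:shift}, its functional has order at most $k-1$. The induction hypothesis applies to $\mu'$.
\end{proof}

\begin{Cor}\label{cor:measure}
For $v\in X$ we have $\mu_v=\sum_Fm_F^v\,dy|_{F^t}$, a finite sum with real analytic densities. \qed
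\end{Cor}

The term attached to $F$ is the restriction of $\mu_v$ to the complement in $F^t$ of all smaller flats. So $m^v_F$ is determined by $v$, and it is a Hermitian quadratic form in $v$.

\section{Proof of the main theorem}\label{sec:proof}

By Proposition \ref{prop:examples}, Theorems A and D are special cases of the following.

\begin{Thm}\label{thm:main}
Every holonomic representation of $G_\R$ has a decomposition of the form in Theorem A. The infinitesimal characters in the $j$-th term lie on the axis of a flat $F$ with $\fb_F$ conjugate to $\fb_j$.
\end{Thm}

We need the reduction to real infinitesimal character (\cite[Thm.~16.10]{Kn}; see also \cite[\S7]{SRV}). It says that every irreducible unitary representation of $G_\R$ has the form
\begin{equation}\label{eqn:real}
\Ind_P^{G_\R}(\sigma\otimes e^{i\nu}).
\end{equation}
Here $\sigma$ is an irreducible unitary representation of the Levi factor $L$ of $P$ with real infinitesimal character $\gl_\sigma$, and $\nu\in\fa_L^*$ is real. The infinitesimal character of (\ref{eqn:real}) is $\gl_\sigma+i\nu$.

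\begin{proof}
Consider the flats $F$ with $m^v_F\ne0$ for some $v\in X$. They form a countable $W$-stable set. Since $X$ is dense and the densities are analytic, $\eta$ is equivalent to the sum of the images of Lebesgue measure on their axes.

Choose one $F$ from each $W$-orbit. Its stabilizer fixes $\gl_F$ and acts linearly on $\fb_F$. Let $C\subset\fb_F$ be an open cone that is a fundamental domain for this action, up to a null set. Then $\pi$ is the direct sum, over the chosen $F$, of representations
$$
\int_C^\oplus\pi_y\,dy,
$$
where $\pi_y$ has infinitesimal character $\gl_F+iy$. For almost all $y$, the components $v_y$ of the vectors $v\in X$ are dense in $\pi_y$. By Corollary \ref{cor:measure} and polarization, $\IP{v_y}{w_y}$ agrees almost everywhere with a real analytic function of $y$.

\emph{There are finitely many families over $F$.} Suppose that (\ref{eqn:real}) has infinitesimal character $\gl_F+iy$. Identify a Cartan subalgebra of $L$ with $\fh$. For some $w\in W$ we have $\gl_\sigma=w\re\gl_F$ and $\nu=w(\im\gl_F+y)$. There are finitely many possibilities for $(P,w,\sigma)$, up to conjugacy. If $y$ avoids finitely many proper affine subspaces, the condition $\nu\in\fa_L^*$ implies $w(\im\gl_F+\fb_F)\subset\fa_L^*$. So we obtain finitely many families
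$$
J_a(y)=\Ind_{P_a}^{G_\R}\bigl(\sigma_a\otimes e^{iw_a(\im\gl_F+y)}\bigr),\qquad y\in\fb_F,
$$
which for almost all $y$ include all irreducible unitary representations of infinitesimal character $\gl_F+iy$.

In the compact picture, the Hecke algebra $R(\fg,K)$ of \cite{KV} acts on $J_a(y)$ by operators depending polynomially on $y$. By Burnside's theorem, applied to each finite set of $K$-types, a family is irreducible either for no $y$ or for almost all $y$. Characters depend analytically on $y$, so two irreducible families are equivalent either for almost all $y$ or only on a null set. After discarding some families, we may assume that the $J_a(y)$ are irreducible and inequivalent for almost all $y$. Then $\pi_y\simeq\bigoplus_am_a(y)J_a(y)$ for almost all $y$.

\emph{Each $m_a(y)$ is constant almost everywhere.} Choose a finite set of $K$-types meeting every $J_a$. Let $e\in R(\fg,K)$ be the corresponding idempotent, and let $V_a=eJ_a(y)$, a finite dimensional space independent of $y$. At a generic point $y_0$, the density theorem says that $eR(\fg,K)e$ maps onto $\bigoplus_a\operatorname{End}(V_a)$.

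By Cramer's rule there is an element $h(y)\in eR(\fg,K)e$, polynomial in $y$, that acts by zero on $V_b$ for $b\ne a$, and by $d(y)$ times a fixed projection of rank one on $V_a$. Here $d$ is a polynomial with $d(y_0)\ne0$. For almost all $y$, the multiplicity $m_a(y)$ is the rank of $h(y)$ on $\pi_y$. This is the rank of the form
$$
(v,w)\mapsto\IP{h(y)v_y}{h(y)w_y}
$$
on $X$. In a countable basis of $X$, all minors of this form are real analytic in $y$. So its rank, finite or infinite, is constant off a null set.

Absorbing $e^{iw_a\im\gl_F}$ into $\sigma_a$, we obtain the required decomposition, with $\fb_j=w_a\fb_F$. Finally, fix a $K_\R$-type. If it occurs in a family over $F$, then $F^t$ lies in the tube given by Lemma \ref{lem:tube}. By (\ref{eqn:finite}) there are finitely many such $F$, and each carries finitely many families.
\end{proof}

\section{Discrete restrictions}\label{sec:discrete}

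We return to an irreducible unitary representation $\pi$ of $G_\R$. We apply the preceding sections to $\pi|_{G'_\R}$, so the measures $\mu_v$ and the flats now lie in $\fh'^*$.

\begin{proof}[Proof of Theorem B]
(1) Suppose that the restriction is a Hilbert direct sum of irreducible representations. Then $\mu_v$ is atomic for each $v\in X$, so it has finite support by Corollary \ref{cor:measure}. By (\ref{eqn:moments}), the space $\cZ(\fg')v$ is finite dimensional. Hence $v$ generates a $(\fg',K')$-module of finite length. This module has a positive invariant form, so it is semisimple. Thus $X$ is a direct sum of irreducible modules.

Conversely, if $X$ is such a sum, then every $\cZ(\fg')v$ is finite dimensional. So every $\mu_v$ has finite support, and all the $\fb_j$ are zero.

(2) Let $\mathcal F$ be the finite $W'$-stable set of flats occurring in the measures $\mu_v$, for $v$ in a basis of $X_0$. Let $\gl_0\in\fh'^*$ lie in no $\fb_F\otimes\C$ with $F\in\mathcal F$. For each $F\in\mathcal F$, choose a linear form $\ell_F$ that vanishes on $\fb_F$ and at no point of $W'\gl_0$. The invariant polynomial
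$$
p(\gl)=\prod_{w\in W'}\prod_{F\in\mathcal F}\ell_F(w\gl-\gl_F)
$$
vanishes on every $F\in\mathcal F$, and its leading part does not vanish at $\gl_0$. By (\ref{eqn:moments}), $z_pX_0=0$. Since $X_0$ generates $\gr X$ over $S(\fg)$, the symbol of $z_p$ vanishes on $AV(X)$. This symbol is the $G'$-invariant polynomial that restricts to the leading part of $p$. So the class of $\gl_0$ is not in the image of $AV(X)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The equivalence of (2) and (3) is standard, and we recall the reason. Each $K'$-isotypic component of $\gr X$ is finitely generated over $S(\fp)^{K'}$. If the invariants of positive degree vanish on $AV(X)$, they act nilpotently, and the components are finite dimensional. If a homogeneous invariant of positive degree does not vanish there, it acts non-nilpotently on some isotypic vector, and that component is infinite dimensional.

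If (2) holds, then $\cZ(\fg')v$ is finite dimensional for all $v\in X$. This gives (1), with finite multiplicities, as in \cite{Ko94}.

Now assume (1). The Casimir element $\Omega'$ of $\fg'$ acts on a constituent by $(\gl_F,\gl_F)-|\rho'|^2$, where $F$ is a flat of dimension zero. By (\ref{eqn:finite}) these numbers are bounded below. So there is a constant $C$ with
\begin{equation}\label{eqn:lower}
\IP{\Omega'u}{u}\ge-C\|u\|^2\qquad\text{for all smooth vectors $u$ of $\pi$.}
\end{equation}
We show that this is impossible if a $K'$-isotypic component of $X$ is infinite dimensional.

Such a component contains unit vectors $v_n$ that are isotypic for $K$, on which the Casimir element of $\fk$ has eigenvalues $h_n^{-2}\to\infty$. Let $\{x_l\}$ be a basis of $\fg_\R$ that is orthonormal for $|x|^2=-B(x,\theta x)$. The Casimir element of $\fg$ acts by a scalar, so $-\sum x_l^2$ acts on $v_n$ by $2h_n^{-2}+O(1)$. Tensoring with $\fg$ moves highest weights by a bounded amount. By induction on $d$, it follows that $\|uv_n\|=O(h_n^{-d})$ for each $u\in\cU_d(\fg)$.

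For a polynomial $P$ on $\fg_\R\simeq\fg_\R^*$, let $\Op_n(P)$ be its symmetrization, with $x\in\fg_\R$ replaced by $-ih_n\pi(x)$. On the vectors $v_n$, the map $\Op_n$ is multiplicative up to $O(h_n)$. After passing to a subsequence, the limit
$$
\omega(P)=\lim_n\IP{\Op_n(P)v_n}{v_n}
$$
exists for every $P$. It satisfies $\omega(1)=1$ and $\omega(|P|^2)\ge0$. It vanishes on the ideal generated by $|\xi|^2-2$, by $\fk'$, and by the homogeneous $G$-invariants of positive degree.

In the Hilbert space defined by $\omega$, the coordinates act as bounded commuting self-adjoint operators. So $\omega$ is integration against a probability measure. Its support consists of nonzero nilpotent elements $\xi\in\fg_\R$ orthogonal to $\fk'_\R$.

For $g\in G_\R$, put $u=\pi(g)\Op_n(P)v_n$ in (\ref{eqn:lower}), multiply by $h_n^2$, and pass to the limit. The symbol of $\Omega'$ is $-B(\pr\xi,\pr\xi)$. Therefore
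$$
\int|P(\xi)|^2\,B\bigl(\pr\Ad(g)\xi,\pr\Ad(g)\xi\bigr)\,d\omega(\xi)\le0 .
$$
Since $P$ is arbitrary, every $\xi$ in the support satisfies
\begin{equation}\label{eqn:elliptic}
B\bigl(\pr\Ad(g)\xi,\pr\Ad(g)\xi\bigr)\le0\qquad(g\in G_\R).
\end{equation}

Fix such a $\xi$. Let $\iota$ be the involution defining $\fg'$; we may take $B$ to be $\iota$-invariant. We have $\pr\xi\in\fp'_\R$, where $B$ is positive. So (\ref{eqn:elliptic}) with $g=1$ gives $\pr\xi=0$, that is, $\iota\xi=-\xi$. The element $[\theta\xi,\xi]$ is then fixed by $\iota$ and negated by $\theta$, so it lies in $\fp'_\R$. It is nonzero, because otherwise $\operatorname{ad}\xi$ would be both normal and nilpotent. Now
$$
\pr\Ad(\exp t\theta\xi)\xi=t[\theta\xi,\xi]+O(t^2),
$$
and this contradicts (\ref{eqn:elliptic}) for small $t\ne0$. Hence (1) implies (2).
\end{proof}

\section{Two applications}\label{sec:appl}

Let $S'$ be a spin module for $\fp'$, and let $D'$ be the Dirac operator of $G'_\R$ on $\cH\otimes S'$. It commutes with the spin cover of $K'_\R$.

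\begin{Cor}
On each isotypic component of $\cH\otimes S'$, the operator $D'$ has finitely many eigenvalues, and the rest of its spectrum is absolutely continuous.
\end{Cor}

\begin{proof}
Let the component have highest weight $\tau$. It involves only finitely many $K'_\R$-types of $\cH$, and so only finitely many flats. By Parthasarathy's formula \cite{Pa}, $D'^2$ acts over the point $\gl_F+iy$ by
$$
|\tau+\rho'_c|^2-(\gl_F,\gl_F)+|y|^2 .
$$
If $\fb_F=0$, this gives one eigenvalue of $D'^2$. Otherwise the image of Lebesgue measure on $\fb_F$ is absolutely continuous.
\end{proof}

Suppose that $G'$ is a symmetric subgroup and that $G'$ and $K'$ have equal rank. The Dirac index of a Harish-Chandra module is computed from its $K$-types as $X\otimes S^+-X\otimes S^-$; see \cite{MPV,MPVZ}. By Theorem C, the two terms of the corresponding expression $X\otimes S'^+-X\otimes S'^-$ have finite multiplicities exactly when $\pi|_{G'_\R}$ is discrete.

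The analogue of the next statement for Harish-Chandra modules is due to Kobayashi and Oshima \cite{KO}.

\begin{Cor}
Let $G_\R$ be connected and simple, and let $\pi_1,\pi_2$ be infinite dimensional irreducible unitary representations. Then $\pi_1\otimes\pi_2$ is discrete if and only if $G_\R/K_\R$ is Hermitian and $AV(X_1)$, $AV(X_2)$ are both contained in $\fp^+$ or both contained in $\fp^-$. In every other case $\pi_1\otimes\pi_2$ has absolutely continuous spectrum.
\end{Cor}

\begin{proof}
Apply Theorems A, B and C to the diagonal in $G_\R\times G_\R$. If the tensor product is discrete, then $\xi_1+\xi_2$ is nilpotent for all $\xi_l\in AV(X_l)$. So $B(\xi_1,\xi_2)=0$. The spans of the two associated varieties are thus orthogonal nonzero $K$-submodules of $\fp$. This forces $\fp=\fp^+\oplus\fp^-$, with both spans equal to the same summand. Conversely, in that case the center of $K$ scales $AV(X_1)\times AV(X_2)$ by a nontrivial character, so condition (3) of Theorem C holds.
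\end{proof}

\appendix
\section{}

We prove the statement used in Section \ref{sec:cones}. It is a form of Sabbah's theorem on adapted fans \cite{Sa}. Let $M$ be an element of a holonomic module over $D=\bigoplus_{\kappa\in\Lambda}e^\kappa\C[\partial]$, and put $E=\C[\partial]M$. Each space $e^\kappa E$ is stable under $\C[\partial]$.

\begin{Lem}\label{lem:bfun}
Let $\Lambda'\subset\Lambda$ be a subgroup, and let $\prec$ be a translation invariant total order on $\Lambda/\Lambda'$. If $\xi\in V$ is annihilated by $\Lambda'$, there is a nonzero polynomial $b$ with $b(\partial_\xi)M\in\sum_{\kappa\prec0}e^\kappa E$.
\end{Lem}

\begin{proof}
Form the $\Lambda/\Lambda'$-graded $D$-module
$$
N=\bigoplus_\gamma\Bigl(\sum_{\kappa\preceq\gamma}e^\kappa E\Big/\sum_{\kappa\prec\gamma}e^\kappa E\Bigr).
$$
It is generated by the class $\bar M$ of $M$, in degree $0$. Let $D_n$ be the span of the $e^\kappa\partial^\alpha$ with $|\kappa|+|\alpha|\le n$. Filter $D_nM$ by the images of the parts of $D_n$ of degree at most $\gamma$. The associated graded space maps onto $D_n\bar M$. So $\dim D_n\bar M\le\dim D_nM$, and $N$ is holonomic.

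The map acting in degree $\gamma$ by $\partial_\xi-\gamma(\xi)$ is a $D$-endomorphism of $N$. It therefore satisfies a nonzero polynomial $b$. Apply this relation to $\bar M$.
\end{proof}

Call a closed cone $\Gamma\subset V$ \emph{adapted} if for each $\xi\in\Gamma$ there is a nonzero polynomial $b$ with
$$
b(\partial_\xi)M\in\sum_{\kappa|_\Gamma\le0,\ \kappa(\xi)<0}e^\kappa E .
$$
For $\xi=0$ one may take $b(s)=s$. A subcone of an adapted cone is adapted.

\begin{Prop}\label{prop:fan}
The space $V$ is a finite union of adapted rational simplicial cones with disjoint interiors.
\end{Prop}

\begin{proof}
Let $S_1\subset S_2\subset\cdots$ be finite sets exhausting $\Lambda\smallsetminus\{0\}$, with $S_1$ containing a basis. The hyperplanes $\kappa=0$, for $\kappa\in S_n$, cut $V$ into closed chambers. It suffices to show that all these chambers are adapted for some $n$, since we may then triangulate them.

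Suppose not. By K\"onig's lemma there are chambers $\Gamma_1\supset\Gamma_2\supset\cdots$, one for each $S_n$, none of which is adapted. Write $\kappa\prec0$ if $\kappa$ is negative on the interior of $\Gamma_n$ for large $n$. This defines a translation invariant total order on $\Lambda$. Let
$$
\Lambda=\Lambda_0\supsetneq\Lambda_1\supsetneq\dots\supsetneq\Lambda_d=0
$$
be its convex subgroups. They are saturated, so they are finite in number. Each $\Lambda/\Lambda_j$ inherits a total order.

For $1\le j\le d$, apply Lemma \ref{lem:bfun} to the vectors of a basis of $\Lambda_j^\perp\subset V$. Let $T_j$ be the finite set of $\kappa$ occurring in the resulting relations. These satisfy $\kappa\prec0$ and $\kappa\notin\Lambda_j$. Modulo $\sum_{\kappa\in T_j}e^\kappa E$, the derivatives along the basis vectors commute and act locally finitely on $E$. So every $\xi\in\Lambda_j^\perp$ admits a nonzero polynomial $b$ with
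\begin{equation}\label{eqn:Tj}
b(\partial_\xi)M\in\sum_{\kappa\in T_j}e^\kappa E .
\end{equation}

The convex subgroup generated by any $\kappa\in T_j$ contains $\Lambda_{j-1}$. Hence there is an integer $a>0$ such that $a\kappa\pm\kappa'\prec0$ for all $j$, all $\kappa\in T_j$, and all $\kappa'$ in a fixed basis of $\Lambda_{j-1}$. For large $n$ these finitely many elements are nonpositive on $\Gamma_n$. That is,
$$
a\kappa\le-|\kappa'|\quad\text{on }\Gamma_n .
$$

Let $0\ne\xi\in\Gamma_n$, and take the least $j$ with $\xi\in\Lambda_j^\perp$. Then $j\ge1$, and some $\kappa'$ in the basis of $\Lambda_{j-1}$ has $\kappa'(\xi)\ne0$. So every $\kappa\in T_j$ is nonpositive on $\Gamma_n$ and negative at $\xi$. By (\ref{eqn:Tj}), $\Gamma_n$ is adapted, a contradiction.
\end{proof}

\end{document}
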